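\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}

\title[The centro-affine Minkowski problem]{A Degree Formula for the Centro-Affine Minkowski Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a degree formula for the centro-affine Minkowski problem, the case $p=-n$ of the $L_p$ Minkowski problem, in every dimension and without symmetry or smallness assumptions. For an open dense set of positive smooth densities there are finitely many solutions, and their signed number is determined by solutions of the same problem on proper subspaces. The proof rests on a classification of all blow-up limits. We also show that the problem is solvable on an open dense set of positive continuous densities, whereas the solvable densities are not dense in $C^3$.
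\end{abstract}
\maketitle

\section{Introduction}

The $L_p$ Minkowski problem of Lutwak \cite{Lutwak} asks which measures on $S^{n-1}$ have the form $S_p(K,\cdot)=h_K^{1-p}S_K$. Here $h_K$ and $S_K$ are the support function and the surface area measure of a convex body $K\subset\R^n$, $n\ge2$. For positive densities, the existence theory is due to Chou and Wang \cite{CW} when $p>-n$ and to Guang, Li, and Wang \cite{GLWsuper} when $p<-n$. The remaining exponent $p=-n$ gives the centro-affine Minkowski problem
\begin{equation}\label{eq:h}
 h^{n+1}\det(\nabla^2h+hI)=f\qquad\text{on }S^{n-1}.
\end{equation}
This equation is equivariant under the noncompact group $SL(n)$, and an obstruction of Kazdan--Warner type \cite{CW} shows that it is not always solvable.

In the plane, a priori estimates and degree criteria were found by Ai, Chou, and Wei \cite{ACW} for even data, and in \cite{JWW,JW} without evenness. In higher dimensions, Lu and Wang \cite{LW} treated rotationally symmetric data, and Jian, Lu, and Zhu \cite{JLZ} treated mirror symmetric data. Jian, Lu, and Wang \cite{JLW} obtained a priori estimates under additional hypotheses, and existence up to a Lagrange multiplier. Further classes of solvable data appear in \cite{GLWcentro,LiQ}. As is pointed out in \cite{GLWsuper}, the main obstacle to a general theory is that blow-up sequences have no unique limit model.

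For discrete measures, Zhu \cite{Zhu} solved the problem for normals in general position. Shan \cite{Shan} recently gave a homological criterion valid for all $p<0$, by studying the volume functional at the boundary of a simplex of parameters. That work is our starting point. Here we determine the boundary behavior for smooth data, where the parameters are ellipsoids and the boundary consists of ellipsoids of lower dimension. The outcome is a counterpart for \eqref{eq:h} of the index counting theorems for Nirenberg's problem \cite{BC,CY,LiY,SZ}.

Let $f$ be positive and smooth, extended to be homogeneous of degree zero. With $u=h^2/2$, equation \eqref{eq:h} reads
\begin{equation}\label{eq:u}
 \det D^2u=f\qquad\text{in }\R^n\setminus\{0\}.
\end{equation}
For a subspace $E$ of dimension $k\ge1$, let $\cU(E)$ be the set of positively $2$-homogeneous functions on $E$ that are smooth, with positive definite Hessian, away from the origin. Integrals over a $k$-dimensional Euclidean space are taken with respect to $(2\pi)^{-k/2}$ times Lebesgue measure. For $v\in\cU(E)$, with Legendre transform $v^*$, set
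\[
 \cJ(E,v)=\int_Ee^{-v^*}+\int_Efe^{-v}.
\]
A \emph{critical pair} $\pi=(E,v)$ is a critical point of $\cJ$ with respect to both variables. This means that
\begin{equation}\label{eq:pair}
 \det D^2v=f\quad\text{on }E\setminus\{0\},\qquad
 \int_E\nabla^\perp f(x)\otimes x\,e^{-v}=0,
\end{equation}
where $\nabla^\perp$ is the component of the gradient in $E^\perp$. The critical pairs with $k=n$ are the solutions of \eqref{eq:u}. Those with $k<n$ are said to be \emph{at infinity}. The \emph{index} $i(\pi)$ is the number of positive directions of $D^2\cJ(\pi)$ minus $k+1$; dilations and translations of the body always supply $k+1$ such directions.

For a critical pair at infinity and $\eta\in E^\perp$, define
\begin{equation}\label{eq:psi}
 \psi(\eta)=
 \begin{cases}
 \displaystyle\frac12\int_E\bigl(f(x+\eta)+f(x-\eta)-2f(x)\bigr),&k=1,\\[3mm]
 \displaystyle\frac1{4\pi}\int_{E\cap S^{n-1}}f_{\eta\eta}\,ds,&k=2,\\[3mm]
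 \displaystyle\frac12\int_E\bigl(f_{\eta\eta}-f_\eta\,\varphi^\eta\bigr)e^{-v},&k\ge3.
 \end{cases}
\end{equation}
Subscripts denote directional derivatives, and $\varphi^\eta$ is any $1$-homogeneous solution of $\cof(D^2v):D^2\varphi^\eta=f_\eta$ on $E$. For linear maps $B$ of $E^\perp$ into itself, put
\[
 \Psi(B)=\int_{E^\perp}\psi(By)e^{-|y|^2/2}.
\]
A critical pair is \emph{nondegenerate} if $D^2\cJ(\pi)$ is nondegenerate and, when $k<n$,
\begin{equation}\label{eq:nd}
 \nabla\Psi(B)\ne0\qquad\text{for all }B\ne0.
\end{equation}
The \emph{weight} $\nu(\pi)$ of such a pair at infinity is the Brouwer degree of $-\nabla(\Psi+\log\det)$ on the cone of positive definite symmetric maps of $E^\perp$.

These notions take a simple form. For $k\ge2$, the function $\psi$ is a quadratic form, and \eqref{eq:nd} says that it is nondegenerate. The weight is then $1$ if $\psi$ is negative definite, and $0$ otherwise. For $k=1$, critical pairs correspond to critical points of $\sqrt{f(e)}+\sqrt{f(-e)}$ on $\R P^{n-1}$, and $i(\pi)$ counts the positive eigenvalues of the Hessian of this function.

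We call $f$ \emph{nondegenerate at infinity} if all its critical pairs at infinity are nondegenerate, and \emph{nondegenerate} if all its critical pairs are.

\begin{theorem}\label{thm:degree}
Let $n\ge2$, and let $f\in C^\infty(S^{n-1})$ be positive and nondegenerate at infinity. Then $f$ has finitely many critical pairs at infinity, and the solutions of \eqref{eq:h} form a compact subset of $C^\infty(S^{n-1})$. If
\[
 d(f):=1-\sum_{\pi\text{ at infinity}}(-1)^{i(\pi)}\nu(\pi)
\]
is not zero, then \eqref{eq:h} is solved by the support function of a smooth uniformly convex body containing the origin in its interior. If $f$ is nondegenerate, there are finitely many solutions, and
\begin{equation}\label{eq:count}
 \sum_{u\text{ solves }\eqref{eq:u}}(-1)^{i(\R^n,u)}=d(f).
\end{equation}
\end{theorem}

The hypothesis holds for generic data.

\begin{theorem}\label{thm:generic}
The nondegenerate functions form an open dense subset of the positive functions in $C^\infty(S^{n-1})$. On this set $d$ is locally constant, and for no $n\ge2$ does it vanish identically.
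\end{theorem}

The criterion $d(f)\ne0$ is sufficient for existence; we do not claim that it is necessary. Its evaluation involves only problems of lower dimension. For $n=3$ these are a function on $\R P^2$ and ordinary differential equations on great circles. The compactness in Theorem~\ref{thm:degree} comes from the following description of blow-up, which holds for all data.

\begin{theorem}\label{thm:blowup}
Let $f_j,f$ be positive and smooth, with $f_j\to f$ in $C^3(S^{n-1})$. Let $u_j\in\cU(\R^n)$ solve $\det D^2u_j=f_j$, and suppose that $\max_{S^{n-1}}|\log u_j|\to\infty$. Then $f$ has a critical pair at infinity $(E,v)$ for which \eqref{eq:nd} fails. Along a subsequence, for suitable $M_j\in SL(n)$,
\[
 u_j\bigl(M_j(x+y)\bigr)\longrightarrow v(x)+\tfrac12|y|^2,\qquad x\in E,\ y\in E^\perp,
\]
locally uniformly.
\end{theorem}

The method also yields existence statements that do not mention critical pairs. We write $\sigma$ for spherical Lebesgue measure.

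\begin{theorem}\label{thm:dense}
There is an open dense set of positive functions $f\in C(S^{n-1})$ for which $f\,d\sigma=dS_{-n}(K,\cdot)$ for some convex body $K$ containing the origin in its interior. For $0<\alpha<1$, every positive smooth function is a $C^\alpha$ limit of smooth functions in this set.
\end{theorem}

For even data in the plane, density in the uniform norm was proved by Ivaki \cite{Ivaki}. The sign condition in the next statement was introduced by Lu and Wang \cite{LW} for rotationally symmetric data.

\begin{corollary}\label{cor:cyclic}
Let $f\in C^\infty(S^2)$ be positive and invariant under one rotation of order at least three. Let $\bar f(\vartheta)$ be its mean over the parallel at polar angle $\vartheta$ from the axis. If
\[
 \bar f''(\pi/2)\int_0^\pi\bar f'(\vartheta)\cot\vartheta\,d\vartheta>0,
\]
then \eqref{eq:h} has a solution.
\end{corollary}

We close with a $C^3$-open set of smooth densities for which there is no solution. It contains densities that the Chou--Wang obstruction does not detect.

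The proof has three parts. First, a Liouville theorem shows that every blow-up limit splits off a quadratic form. Second, the leading term of the obstruction transverse to $E$ is computed from the linear equation for the first derivatives of the solution; no expansion of the solution itself is needed. Third, a logarithmic barrier on the space of ellipsoids restores compactness, and we count the solutions that escape as the barrier is removed. The last part is modeled on the subcritical approximation in \cite{LiY,SZ}.

\section{Preliminaries}

A homogeneous function is identified with its restriction to the unit sphere. Its smoothness, bounds, and convergence refer to that restriction. For matrices, $|A|$ and $A:B$ are the Hilbert--Schmidt norm and product, and $A[\xi]=\langle A\xi,\xi\rangle$. We write $W=\cof D^2w$, and similarly $W_j$ and $W_0$. This matrix is divergence free. If $w>0$ is $2$-homogeneous on $\R^r$ and $g$ is $a$-homogeneous with $r+a>0$, then
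\begin{equation}\label{eq:radial}
 2\int wg\,e^{-w}=(r+a)\int g\,e^{-w}.
\end{equation}

Call $w$ \emph{admissible}, with constant $\Lambda$, if it is convex, $2$-homogeneous, positive away from the origin, and $\Lambda^{-1}\le\det D^2w\le\Lambda$ in the sense of Aleksandrov. We use the following standard facts; see \cite{Figalli}. Monge--Amp\`ere measures converge weakly under locally uniform convergence. By Caffarelli's theory, an admissible function is strictly convex and $C^1$, and it is smooth wherever the right-hand side is. The interior estimates are uniform along sequences that converge to a strictly convex limit. By John's lemma and Aleksandrov's estimate, $C^{-1}\le w\circ M\le C$ for some $M\in SL(r)$, where $C=C(r,\Lambda)$.

Set $\Gamma(w)=\int z\otimes z\,e^{-w}$, and let $\Gamma^\circ(w)$ be its trace-free part. We call $w$ \emph{isotropic} if $\Gamma^\circ(w)=0$. For $M\in SL(r)$ we have $\Gamma(w)=M\Gamma(w\circ M)M^T$. Hence every admissible isotropic $w$ satisfies
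\begin{equation}\label{eq:C0}
 C(r,\Lambda)^{-1}\le w\le C(r,\Lambda)\qquad\text{on }S^{r-1}.
\end{equation}

Write $z=(x,y)\in\R^k\times\R^l=\R^r$, with $k\ge1$ and $l\ge0$. A function $w=v(x)+c|y|^2$ with $v\in\cU(\R^k)$ and $c>0$ is called \emph{split}. Its Hessian is bounded and uniformly positive, but is in general discontinuous on $\{x=0\}$. For split $w$, and in particular for $w\in\cU(\R^r)$, put
\[
 (\phi,\chi)_w=\int\phi\chi\det D^2w\;e^{-w},\qquad
 \cE_w(\phi,\chi)=\int\langle W\nabla\phi,\nabla\chi\rangle e^{-w}.
\]
Since $W\nabla w=(\det D^2w)z$, integration by parts gives, for $a$-homogeneous $\phi$,
\begin{equation}\label{eq:parts}
 \int\chi\,(W:D^2\phi)\,e^{-w}=a(\phi,\chi)_w-\cE_w(\phi,\chi).
\end{equation}
Let $X$ be the space of $2$-homogeneous functions in $H^1_{\rm loc}(\R^r)$. The first variation of $\int e^{-w^*}+\int Fe^{-w}$ is $\int\phi(\det D^2w-F)e^{-w}$. At a solution, the second variation is therefore the form
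\[
 H_w(\phi,\chi)=2(\phi,\chi)_w-\cE_w(\phi,\chi),\qquad\phi,\chi\in X.
\]

\begin{lemma}\label{lem:spectrum}
Let $w=v(x)+c|y|^2$ be split. The eigenfunctions of $\cE_w$, relative to $(\cdot,\cdot)_w$, with eigenvalue $1$ are the linear functions. The form $H_w$ has $l$ more positive directions than $H_v$, and its nullity exceeds that of $H_v$ by $kl+l(l+1)/2$.
\end{lemma}

\begin{proof}
Suppose that $r\ge2$, and use $s=\sqrt{2w}$ as a radial coordinate. The metric $D^2w$ has the form $ds^2+s^2g$, and the measure in $(\cdot,\cdot)_w$ has the form $s^{r-1}e^{-s^2/2}ds\,d\varrho$. Here $g$ and $\varrho$ are comparable to the Euclidean metric and measure on $\{s=1\}$. Write the eigenvalues of $\int|\nabla\chi|_g^2d\varrho$ in $L^2(\varrho)$ as $a_i(a_i+r-2)$, where $0=a_0<a_1\le\cdots$. By separation of variables, the eigenvalues of $\cE_w$ are the numbers $a_i+2j$ with integers $i,j\ge0$. For $0$-homogeneous $\chi$, \eqref{eq:radial} gives
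\begin{equation}\label{eq:polar}
 H_w(s^2\chi,s^2\chi)=c_r\int\bigl(2r\chi^2-|\nabla\chi|_g^2\bigr)d\varrho,\qquad c_r>0.
\end{equation}
Thus the positive directions of $H_w$ are counted by the eigenvalues of $\cE_w$ below $2$, and its nullity is one less than the multiplicity of the eigenvalue $2$. When $l=0$, the operator on $\{s=1\}$ is the Hilbert--Brunn--Minkowski operator. Hilbert's theorem (see \cite[Section~5]{KM}) then states that $a_1=\dots=a_k=1<a_{k+1}$, the eigenfunctions being linear.

If $r=1$, use the variable $\pm\sqrt{2w}$. The even Hermite polynomials, together with the odd ones multiplied by a suitable constant on each half-line, form a complete system of eigenfunctions. The eigenvalues $0,1,2,\dots$ are simple, and the same statements hold.

Finally, the operator of $\cE_w$ is the sum of that of $\cE_v$ and the Ornstein--Uhlenbeck operator in $y$. The latter has eigenvalues $0,1,2,\dots$ with multiplicities $1,l,l(l+1)/2,\dots$. Adding the spectra proves the lemma.
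\end{proof}

By Lemma~\ref{lem:spectrum}, \eqref{eq:parts}, and the Fredholm alternative, the second condition in \eqref{eq:pair} is exactly the condition for $\varphi^\eta$ to exist. It also makes \eqref{eq:psi} independent of the choice of $\varphi^\eta$. The form $\int_Ef_\eta\varphi^{\eta'}e^{-v}$ is symmetric in $\eta,\eta'$.

The next lemma replaces uniform ellipticity. Its first step is a variant of the strong convergence of Hessians proved by De Philippis and Figalli \cite{DF}.

\begin{lemma}\label{lem:convergence}
Let $r\ge2$. Suppose that $w_j,\tilde w_j\in\cU(\R^r)$ are admissible with a common constant and converge to a split function $w_0$, and that their Hessian determinants converge in measure to $\det D^2w_0$. Then
\[
 \bar W_j:=\int_0^1\cof D^2\bigl((1-t)w_j+t\tilde w_j\bigr)dt\longrightarrow W_0\quad\text{in }L^1_{\rm loc}.
\]
Let $\phi_j$ be smooth and homogeneous of a fixed degree $1$ or $2$, with $\bar W_j[\nabla\phi_j]+\phi_j^2$ bounded in $L^1_{\rm loc}$. Then a subsequence converges in $L^2_{\rm loc}$ to some $\phi\in H^1_{\rm loc}$, and $\bar W_j\nabla\phi_j\to W_0\nabla\phi$ as distributions.
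\end{lemma}

\begin{proof}
Put $G_j=(D^2w_0)^{-1}D^2w_j$. On $\{x\ne0\}$ the nonnegative functions $\tr G_j-r-\log\det G_j$ tend to zero as distributions, and hence in $L^1_{\rm loc}$. Thus $D^2w_j\to D^2w_0$ locally in measure. The same holds for $\tilde w_j$, so $\bar W_j\to W_0$ locally in measure. The trace of $\cof D^2w$ is a coefficient of the polynomial $s\mapsto\det D^2(w+s|z|^2/2)$, so it is weakly continuous on convex functions. By Scheff\'e's lemma, $\tr\bar W_j$ and $\Delta w_j$ converge in $L^1_{\rm loc}$. Therefore so do $\bar W_j$ and $D^2w_j$.

The cofactor map is monotone on positive matrices, so $\bar W_j\ge W_j/r\ge c(D^2w_j)^{-1}$. On a cube $Q$ of side $\delta$ in a fixed ball, the oscillation of $w_j/\delta$ is bounded. The Brascamp--Lieb variance inequality \cite{BL} for the density $e^{-w_j/\delta}\mathbf 1_Q$ thus gives
\[
 \int_Q|\phi_j-(\phi_j)_Q|^2\le C\delta\int_Q(D^2w_j)^{-1}[\nabla\phi_j],
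\]
where $(\phi_j)_Q$ is the mean value. Summing over a grid proves compactness in $L^2_{\rm loc}$. We may assume that $\bar W_j^{1/2}\nabla\phi_j$ converges weakly in $L^2_{\rm loc}$. The bounds above give $\bar W_j^{\pm1/2}\to W_0^{\pm1/2}$ strongly in $L^2_{\rm loc}$. Hence the weak limit is $W_0^{1/2}\nabla\phi$, and the remaining assertions follow.
\end{proof}

We use the formula for $\Psi$ also for maps $B:\R^l\to E^\perp$ with $l\le n-k$. This amounts to adding zero columns to $B$.

\begin{lemma}\label{lem:weight}
Assume \eqref{eq:nd}. Then $\nabla\Psi(B)B^T\ne0$ for $B\ne0$. The zeros of $\Xi=-\nabla(\Psi+\log\det)$ in the positive definite cone are the solutions of $\nabla\Psi(b)\,b=-I$, and they form a compact set. The weight is $1$ if $\psi<0$ away from the origin. It is $0$ if $\psi\ge0$, or if $k\ge2$ and $\psi$ is not negative definite.
\end{lemma}

\begin{proof}
The matrix $\nabla\Psi(B)=\int\nabla\psi(By)\otimes y\,e^{-|y|^2/2}$ vanishes on $\ker B$ by parity. This proves the first assertion. Since $\Psi+\log\det$ is invariant under right multiplication by rotations, its full gradient vanishes at a zero of $\Xi$. This gives the stated equation. By homogeneity and the first assertion, the equation bounds $|b|$ from above and below, and then it bounds $|b^{-1}|=|\nabla\Psi(b)|$.

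A negative $\psi$ can be deformed, through negative functions of the same homogeneity, to a concave one. Then $\Psi+\log\det$ is strictly concave and has a maximum, so the degree is $1$. If $\psi\ge0$, the trace of $\nabla\Psi(b)b$ is nonnegative, so there are no zeros. If $\psi=\frac12Q[\,\cdot\,]$, the equation reads $Qb^2=-I$, which forces $Q<0$.
\end{proof}

\section{Degeneration along a subspace}

\subsection{Splitting of the limit}
The following Liouville theorem uses the classical fact that second derivatives in an invariant direction are subsolutions; compare Caffarelli and Li \cite{CL}. A splitting theorem for a different weighted equation is proved in \cite{LLMZ}.

\begin{lemma}\label{lem:split}
Let $w$ be admissible and isotropic on $\R^k\times\R^l$. Suppose that $\det D^2w=F(x)$, where $F$ is smooth and $0$-homogeneous on $\R^k$. Then $w$ is split.
\end{lemma}

\begin{proof}
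Let $F_j(x)$ be mollifications of $F$. Solve $\det D^2w_j=F_j$, with boundary value $3$, in smooth uniformly convex domains converging to $\{w<3\}$. Then $w_j\to w$ locally uniformly, and smoothly in $\{x\ne0\}$. Let $\partial_1$ denote differentiation along a unit vector in $\R^l$, and put $\zeta_j=\partial_1^2w_j$.

Pogorelov's argument bounds $\zeta_j$, because it differentiates the equation in this direction only. Indeed, let $u=w_j-2$, and consider a maximum point of $\log u_{11}+\log|u|+u_1^2/2$ in $\{u<0\}$. After a unimodular change of variables preserving $\partial_1$, the Hessian is diagonal there. Applying $u^{ab}\partial_{ab}$, and using $u_{11a}/u_{11}=-u_a/u$ for $a\ne1$, we obtain
\[
 0\ge u_{11}+\frac ru-\frac{u_1^2}{u^2u_{11}}.
\]
Hence $0\le\zeta_j\le C$ on $\{w_j<1\}$.

By concavity of $\log\det$ we have $W_j:D^2\zeta_j\ge0$, and so $W_j:D^2(\zeta_j^2)\ge2W_j[\nabla\zeta_j]$. Multiplying by $(1-w_j)_+^2$ and integrating by parts twice gives
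\begin{equation}\label{eq:cacc}
 \int(1-w_j)_+^2W_j[\nabla\zeta_j]\le
 \int_{\{w_j<1\}}\zeta_j^2\bigl(W_j[\nabla w_j]-rF_j(1-w_j)\bigr).
\end{equation}
The same integration by parts shows that the right-hand side vanishes if $\zeta_j$ is replaced by $1$. Moreover, $W_j[\nabla w_j]\to2wF$ almost everywhere. In polar coordinates,
\begin{equation}\label{eq:zero}
 \int_{\{w<1\}}g\,\bigl(2w-r(1-w)\bigr)=0
\end{equation}
for every bounded $0$-homogeneous $g$. Taking $g=F$ and using Scheff\'e's lemma, we see that $W_j[\nabla w_j]\mathbf 1_{\{w_j<1\}}$ converges in $L^1$. By \eqref{eq:zero} with $g=(\partial_1^2w)^2F$, the right-hand side of \eqref{eq:cacc} tends to zero. Thus $\partial_1^2w$ is locally constant on $\{x\ne0\}$. If $k=1$, the two constants agree by continuity of $w$.

It follows that $w=Q[y]+\langle a(x),y\rangle+v(x)$ with a constant matrix $Q>0$. This function is convex in $x$ for every $y$, so $a$ is linear. Isotropy forces $a=0$ and $Q=cI$. Finally, $v\in\cU(\R^k)$ by regularity in $\{x\ne0\}$.
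\end{proof}

\subsection{The transverse part of the obstruction}
Let $1\le k<r\le n$ and $l=r-k$. Let $f_j\to f$ in $C^3$ be positive and smooth. Consider injective linear maps
\[
 A_j:\R^r\to\R^n,\qquad A_j(x,y)=\theta_jx+B_jy.
\]
Assume that $\theta_j$ converges to an injective map $\theta$ with image $E$, that $B_j$ takes values in $E^\perp$, and that
\[
 \eps_j=|B_j|\to0,\qquad B_j/\eps_j\to B.
\]
Let $w_j\in\cU(\R^r)$ be isotropic, admissible with a common constant, and convergent to $w_0$. Write
\begin{gather*}
 \det D^2w_j=f_j\circ A_j+q_j,\qquad g_j=(\nabla^\perp f_j)\circ A_j,\\
 P_j=\int g_j\otimes x\,e^{-w_j},\qquad N_j=\int g_j\otimes y\,e^{-w_j}.
\end{gather*}
Since $|g_j|\le C/(|x|+|B_jy|)$, we always have
\begin{equation}\label{eq:crude}
 |N_j|\le C\log(1/\eps_j).
\end{equation}
Set $\omega(\eps)=1$ if $k=1$, $\omega(\eps)=\eps\log(1/\eps)$ if $k=2$, and $\omega(\eps)=\eps$ if $k\ge3$.

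\begin{proposition}\label{prop:key}
Suppose in addition that
\begin{equation}\label{eq:hyp}
 |P_j|+\|q_j\|_{C^1}\le C\eps_j\bigl(\omega(\eps_j)+|N_j|\bigr).
\end{equation}
Then $w_0$ is split, and $(E,v)$ is a critical pair of $f$ for a positive multiple $v$ of $w_0(\theta^{-1}\cdot\,,0)$. Moreover,
\[
 N_j/\omega(\eps_j)\longrightarrow\kappa\,\nabla\Psi(B),
\]
where $\kappa>0$ depends only on $\theta$ and $w_0$.
\end{proposition}

\begin{proof}
By \eqref{eq:crude} and \eqref{eq:hyp}, $P_j\to0$ and $q_j\to0$. Hence $\det D^2w_0=f(\theta x)$, and $w_0$ is split by Lemma~\ref{lem:split}. Make a fixed linear change of $x$ and a fixed dilation of $y$ which together preserve volume, and multiply all $A_j$ by a fixed constant. In this way we may assume that $\R^k=E$, that $\theta$ is the inclusion, and that $w_0=v(x)+|y|^2/2$. This multiplies $B_j$ and $N_j$ by positive constants, which accounts for $\kappa$. Isotropy is not used again. Dominated convergence in $P_j$ gives \eqref{eq:pair}.

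We write $\eps=\eps_j$ and $\|\chi\|_j^2=\cE_{w_j}(\chi,\chi)+(\chi,\chi)_{w_j}$. Put $\lambda_j=\log(1/\eps)$ if $k=1$, and $\lambda_j=1$ otherwise.

\smallskip\noindent\emph{Step 1. A Hardy inequality.} We claim that
\begin{equation}\label{eq:hardy}
 \int m_j|\chi|e^{-w_j}\le C\lambda_j\|\chi\|_j,\qquad
 m_j=\frac1{|x|+|B_jy|}+\frac{\mathbf 1_{\{|x|>\eps\}}}{|x|}.
\end{equation}
For $\Phi=\chi e^{-w_j}$ we have
\[
 \int m_j|\Phi|\le C\lambda_j\int t_j(y)\bigl(|\Phi|+|\nabla_x\Phi|\bigr).
\]
If $k\ge2$, this holds with $t_j=1$, since $\operatorname{div}(x/|x|)=(k-1)/|x|$. If $k=1$, it holds with $t_j=\log(2+\eps/|B_jy|)$. Indeed, $\int_{-1}^1m_j\,dx\le C\lambda_jt_j$, and $\sup_x|\Phi|$ is at most the variation of $\Phi$ in $x$. In both cases $t_j$ is bounded in every Gaussian $L^2$ space. Now
\begin{gather*}
 |\nabla_x\chi|^2\le\Delta_xw_j\,(D^2w_j)^{-1}[\nabla\chi],\\
 \int t_j^2\,\Delta_xw_j\,e^{-w_j}=\int t_j^2|\nabla_xw_j|^2e^{-w_j}\le C.
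\end{gather*}
The Cauchy--Schwarz inequality gives \eqref{eq:hardy}.

\smallskip\noindent\emph{Step 2. Derivatives in $y$ are almost linear.} Fix $\xi\in\R^l$. Write $\partial_\xi w_j=\ell_j+\rho_j$, where $\ell_j$ is linear and $\rho_j$ is $(\cdot,\cdot)_{w_j}$-orthogonal to the linear functions. Since $\nabla w_j\to\nabla w_0$, we have $\ell_j\to\langle\xi,y\rangle$. Differentiating the equation and using \eqref{eq:parts} gives
\begin{equation}\label{eq:rho}
 (\rho_j,\chi)_{w_j}-\cE_{w_j}(\rho_j,\chi)
 =\int\bigl(\langle g_j,B_j\xi\rangle+\partial_\xi q_j\bigr)\chi\,e^{-w_j}.
\end{equation}
By \eqref{eq:hardy}, the right-hand side is bounded by $C\lambda_j(\eps+\|q_j\|_{C^1})\|\chi\|_j$. We claim that
\begin{equation}\label{eq:rhobound}
 \|\rho_j\|_j\le C\lambda_j\bigl(\eps+\|q_j\|_{C^1}\bigr).
\end{equation}
If not, then along a subsequence the functions $\hat\rho_j=\rho_j/\|\rho_j\|_j$ satisfy \eqref{eq:rho} with right-hand side $o(1)\|\chi\|_j$. Taking $\chi=\hat\rho_j$ gives $(\hat\rho_j,\hat\rho_j)_{w_j}\to1/2$. By Lemma~\ref{lem:convergence}, a subsequence converges to a nonzero eigenfunction of $\cE_{w_0}$ with eigenvalue $1$ that is orthogonal to the linear functions. This contradicts Lemma~\ref{lem:spectrum}.

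\smallskip\noindent\emph{Step 3. A cancellation.} Put $g_j^0(x)=\nabla^\perp f_j(\theta_jx)\mathbf 1_{\{|x|>\eps\}}$. This function does not depend on $y$, so $\int g_j^0\,\partial_\xi w_j\,e^{-w_j}=0$. Therefore
\begin{equation}\label{eq:cancel}
 \int g_j\ell_je^{-w_j}=I_j-\int g_j^0\rho_je^{-w_j},\qquad
 I_j=\int(g_j-g_j^0)\ell_je^{-w_j}.
\end{equation}
The left-hand side equals $N_j\xi+o(|N_j|+|P_j|)$. We evaluate $I_j$, writing $D_\perp^2$ for the Hessian in the directions of $E^\perp$.

Let $k\ge3$. Then $|g_j-g_j^0|\le C\eps(1+|y|)/|x|^2$, and dominated convergence gives
\[
 I_j/\eps\longrightarrow\int_E(D_\perp^2f)B\xi\,e^{-v}.
\]

Let $k=2$. The regions $|x|<\eps$ and $|x|>1$ contribute $O(\eps)$. Between them,
\[
 g_j-g_j^0=D_\perp^2f_j(\theta_jx)B_jy+O(\eps^2|y|^2/|x|^3).
\]
The remainder contributes $O(\eps)$. Replacing $\ell_je^{-w_j}$ by its value at $(0,y)$ also costs $O(\eps)$. Polar coordinates in $x$ now give
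\[
 \frac{I_j}{\eps\log(1/\eps)}\longrightarrow\frac1{2\pi}\int_{E\cap S^{n-1}}(D_\perp^2f)B\xi\,ds=\nabla\Psi(B)\xi.
\]

Let $k=1$. After the substitution $x=\eps t$, the integrand of $I_j$ is $(\ell_je^{-w_j})(\eps t,y)$ times
\[
 \nabla^\perp f_j(\theta_jt+B_jy/\eps)-\nabla^\perp f_j(\theta_jt)\mathbf 1_{\{|t|>1\}}.
\]
This factor is $O(|y|/t^2)$ for $|t|>1$. For $|t|<1$ it is at most $C/(|t|+|B_jy|/\eps)$, which is bounded in $L^{3/2}_{\rm loc}$. We may therefore pass to the limit. Symmetrizing the limit under $y\mapsto-y$, we obtain
\[
 I_j\longrightarrow\frac12\iint\bigl(\nabla^\perp f(t+By)-\nabla^\perp f(t-By)\bigr)\langle\xi,y\rangle e^{-|y|^2/2}=\nabla\Psi(B)\xi.
\]

\smallskip\noindent\emph{Step 4. The last term.} By \eqref{eq:hardy}, \eqref{eq:rhobound}, and \eqref{eq:hyp},
\[
 \Bigl|\int g_j^0\rho_je^{-w_j}\Bigr|\le C\eps\lambda_j^2(1+|N_j|).
\]
Letting $\xi$ run through a basis in \eqref{eq:cancel}, we find that $N_j=O(\omega(\eps))$. If $k\le2$, then $\eps\lambda_j^2=o(\omega(\eps))$, and the proof is complete.

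If $k\ge3$, then $\|q_j\|_{C^1}=O(\eps^2)$. Both $g_j$ and $g_j^0$ converge to $\nabla^\perp f(x)$ in $L^2_{\rm loc}$, because they are dominated by $C/|x|$. By Lemma~\ref{lem:convergence}, every subsequence of $\rho_j/\eps$ has an $L^2_{\rm loc}$ limit point $\rho$. By \eqref{eq:rho}, it is a weak solution of $W_0:D^2\rho=f_{B\xi}(x)$. By Lemma~\ref{lem:spectrum}, $\rho-\varphi^{B\xi}(x)$ is linear. Linear functions integrate to zero against $\nabla^\perp f(x)e^{-w_0}$, by \eqref{eq:pair} and parity in $y$. Hence
\[
 N_j\xi/\eps\longrightarrow\int_E\bigl((D_\perp^2f)B\xi-\varphi^{B\xi}\,\nabla^\perp f\bigr)e^{-v}=\nabla\Psi(B)\xi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
We treat, more generally, critical pairs $(E_j,v_j)$ of $f_j$ of a fixed dimension $r$, with $\max|\log v_j|\to\infty$. Choose $A_j:\R^r\to E_j$ with $|A_j|=1$, and $c_j>0$, such that $w_j=c_jv_j\circ A_j$ is isotropic and $\det D^2w_j=f_j\circ A_j$. By \eqref{eq:C0} we may assume that $A_j$ and $w_j$ converge. The image $E$ of $\lim A_j$ has dimension $k<r$, since otherwise $\log v_j$ would be bounded. Rotate $\R^r$ so that $A_j^{-1}(E^\perp)=\R^l$. Along a subsequence we are then in the setting of Proposition~\ref{prop:key}, with $q_j=0$.

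Criticality of $(E_j,v_j)$ implies that $A\mapsto\int f_j(Az)e^{-w_j}$ is stationary at $A_j$. Thus $P_j=0$ and $N_j=0$. The proposition gives the asserted limit, together with $\nabla\Psi(B)=0$, where $|B|=1$.
\end{proof}

\begin{corollary}\label{cor:compact}
If $f$ is nondegenerate at infinity, it has finitely many critical pairs at infinity, and the solution set of \eqref{eq:u} is compact in $C^\infty$. Both nondegeneracy conditions on $f$ are open in $C^\infty$, and $d$ is locally constant.
\end{corollary}

\begin{proof}
Let $f_j\to f$ in $C^\infty$. By the preceding proof and interior regularity, every sequence of critical pairs of $f_j$ has a subsequence that converges smoothly to a critical pair of $f$. By the implicit function theorem, a pair with nondegenerate $D^2\cJ$ is isolated and has a unique continuation. Its index, condition \eqref{eq:nd}, and its weight persist.
\end{proof}

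\section{The parameter space in isotropic position}

\subsection{A fixed point formulation}

\begin{lemma}\label{lem:S}
For $\gamma\in L^\infty(S^{n-1})$ there is a unique admissible $u=\cS(\gamma)$ with
\[
 \det D^2u=e^\gamma(u/|z|^2)^{n+1}.
\]
It is smooth if $\gamma$ is. On bounded subsets of $L^\infty$, the functions $\log\cS(\gamma)$ are uniformly bounded and Lipschitz, and
\begin{equation}\label{eq:lip}
 \|\cS(\gamma_0)-\cS(\gamma_1)\|_\infty\le C\|\gamma_0-\gamma_1\|_{L^{n-1}}.
\end{equation}
\end{lemma}

\begin{proof}
With $h=\sqrt{2u}$ and $D_h=\nabla^2h+hI$, the equation is $\det D_h=Gh^{n+1}$, where $G=2^{-n-1}e^\gamma$. This is the $L_{n+2}$ Minkowski problem. It has at most one solution \cite{Lutwak}, and a smooth one for smooth positive $G$ \cite{CW}. Evaluating the equation at the extrema of $h$ gives the bounds. By approximation, it remains to prove \eqref{eq:lip} for smooth data.

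Let $\delta=\|\gamma_0-\gamma_1\|_{L^{n-1}}>0$. Choose a smooth even density $m\ge\delta^{n-1}$, of integral at most $C\delta^{n-1}$, such that
\[
 (G_0h_0^{n+1})^{1/(n-1)}+m^{1/(n-1)}\ge(G_1h_0^{n+1})^{1/(n-1)}.
\]
Let $M$ be the origin-symmetric body with $dS_M=m\,d\sigma$. The isoperimetric inequality gives
\[
 \delta^{n-1}\int h_M\,d\sigma\le nV(M)\le C\delta^n,
\]
so $0<h_M\le C\delta$. By Minkowski's determinant inequality, $\tilde h=h_0+h_M$ satisfies $\det D_{\tilde h}\ge G_1h_0^{n+1}$. At a point where $\tilde h/h_1$ attains its maximum $t$, we get
\[
 h_0^{n+1}\le t^{n-1}h_1^{n+1}=t^{-2}\tilde h^{n+1}.
\]
Thus $t\le1+C\delta$ and $h_0\le(1+C\delta)h_1$. Interchanging the indices completes the proof.
\end{proof}

Let $F_\theta$ be a $C^2$ family of uniformly positive functions in $L^\infty(S^{n-1})$, with $\theta$ in an open subset of a Euclidean space. Let $b(\theta)$ be of class $C^2$, and let $Z$ range over the trace-free symmetric matrices. Consider the Lagrangian
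\begin{equation}\label{eq:L}
 \cL(\theta,w,Z)=\int e^{-w^*}+\int\bigl(F_\theta+Z[z]\bigr)e^{-w}+b(\theta).
\end{equation}
By \eqref{eq:radial}, it is stationary in $(w,Z)$ exactly when
\begin{equation}\label{eq:EL}
 \det D^2w=F_\theta+q,\qquad q=\frac{(n+2)Z[z]}{2w},\qquad\Gamma^\circ(w)=0.
\end{equation}
We associate with $\cL$ the map
\begin{equation}\label{eq:F}
 \cF(\theta,w,Z)=\Bigl(-\nabla_\theta\cL,\ w-\cS\Bigl(\log\frac{F_\theta+q}{w^{n+1}}\Bigr),\ -\Gamma^\circ(w)\Bigr).
\end{equation}
It is defined for positive $w\in C(S^{n-1})$ and small $Z$, and it is a compact perturbation of the identity. Its last two components vanish exactly when \eqref{eq:EL} holds. In that case $w\in\cU(\R^n)$ if $F_\theta$ is smooth.

\subsection{Local degrees}
At a zero $(\theta_0,w_0,0)$ of $\cF$ with $w_0$ split, the Hessian of $\cL$ is the quadratic form
\begin{equation}\label{eq:hess}
 H_{w_0}(\phi,\phi)-2\int\bigl(\dot F+\dot Z[z]\bigr)\phi\,e^{-w_0}+\int\ddot Fe^{-w_0}+\ddot b
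\end{equation}
in $(\dot\theta,\phi,\dot Z)$, $\phi\in X$. Dots on $F$ and $b$ denote derivatives in the direction $\dot\theta$. Since $w_0$ need not be $C^2$, the usual index formula requires a proof.

\begin{lemma}\label{lem:index}
If \eqref{eq:hess} is nondegenerate and has $i$ positive directions, then the zero is isolated and its Leray--Schauder index is $(-1)^i$.
\end{lemma}

\begin{proof}
Write $w_0=\cS(\gamma_0)$ and $F_0=F_{\theta_0}$. By \eqref{eq:polar},
\[
 (\phi,\chi)_*=(n+1)(\phi/w_0,\chi)_{w_0}-H_{w_0}(\phi,\chi)
\]
is equivalent to the $H^1$ inner product on $X$. So for $\gamma\in L^\infty$ the uniformly elliptic equation
\begin{equation}\label{eq:lin}
 \operatorname{div}(W_0\nabla\phi)=F_0\bigl(\gamma+(n+1)\phi/w_0\bigr)
\end{equation}
has a unique solution $\phi=\cS'\gamma\in X$. By the De Giorgi--Nash theorem, $\cS'$ maps $L^\infty$ boundedly into a H\"older space.

We claim that if $t_j\to0$ and $\gamma_j\to\gamma$ weak* in $L^\infty$, then
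\begin{equation}\label{eq:diff}
 \Phi_j:=\bigl(\cS(\gamma_0+t_j\gamma_j)-w_0\bigr)/t_j\longrightarrow\cS'\gamma\quad\text{in }L^2.
\end{equation}
Replace $\gamma_0$ and $\gamma_j$ by uniformly bounded smooth functions at $L^{n-1}$ distance $o(t_j)$ from them. By \eqref{eq:lip}, this changes $\Phi_j$ by $o(1)$. We then have $\Phi_j=(\tilde w_j-w_j)/t_j$, with $w_j,\tilde w_j$ as in Lemma~\ref{lem:convergence}. By \eqref{eq:lip}, both $\Phi_j$ and
\[
 \operatorname{div}(\bar W_j\nabla\Phi_j)=(\det D^2\tilde w_j-\det D^2w_j)/t_j
\]
are bounded. Since $\bar W_j$ is bounded in $L^1_{\rm loc}$, Caccioppoli's inequality bounds $\bar W_j[\nabla\Phi_j]$ in $L^1_{\rm loc}$. By Lemma~\ref{lem:convergence}, the sequence $\Phi_j$ is precompact in $L^2$ and every limit solves \eqref{eq:lin}. This proves \eqref{eq:diff}.

Let $\cF'$ be the formal linearization of $\cF$, with $\cS'$ as the derivative of $\cS$. By \eqref{eq:lin} and \eqref{eq:radial}, $-\cF'$ represents the form \eqref{eq:hess} when $X$ carries the product $(\cdot,\cdot)_*$. Its eigenvectors with nonpositive eigenvalue are the same in $X$ and in $C(S^{n-1})$, by elliptic regularity. Hence $\cF'$ is invertible and has degree $(-1)^i$.

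It remains to show that the linear homotopy from $\cF$ to $\cF'$ has no other zeros near the given one. Suppose that it has zeros $(\theta_0,w_0,0)+t_j(\dot\theta_j,\phi_j,\dot Z_j)$, where $t_j\to0$ and the directions have norm one. The argument of $\cS$ is $\gamma_0+t_j\gamma_j$, with $\gamma_j$ bounded, and we may assume weak* convergence. Up to a uniform $o(1)$, the function $\phi_j$ is a convex combination of $\Phi_j$ and $\cS'\gamma_j$. By \eqref{eq:diff}, a subsequence of the directions converges in $L^2$ to an element of $\ker\cF'=\{0\}$. Then $\gamma_j\to0$ in $L^{n-1}$. By \eqref{eq:lip} and the H\"older bound for $\cS'$, it follows that $\phi_j\to0$ uniformly. This contradicts the normalization.
\end{proof}

Let $m=n(n+1)/2-1$ be the dimension of the space of multipliers $Z$, and set $\varsigma=(-1)^{n+1+m}$. The derivative of $\Gamma^\circ$ is onto. Thus \eqref{eq:hess} is nondegenerate if its restriction to
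\begin{equation}\label{eq:slice}
 \{\dot Z=0,\ d\Gamma^\circ(\phi)=0\}
\end{equation}
is, and it then has $m$ more positive directions than this restriction.

Let $\pi=(E,v)$ be a critical pair, and choose orthonormal coordinates with $E=\R^k$ and $l=n-k$. Let $\theta=\binom{A_1}{A_2}$ range over the $n\times k$ matrices whose upper block $A_1$ is symmetric, positive definite, and of trace one. Denote by $\cF^E$ the map \eqref{eq:F} for $F_\theta(z)=f(\theta x)$ and $b=0$. It has a unique zero $z_\pi=(\theta_\pi,w_\pi,0)$ with $A_2=0$ and
\[
 w_\pi=c_1v(A_1x)+c_2|y|^2.
\]
Indeed, isotropy determines $A_1$ and $c_1/c_2$, and the equation fixes the scale.

\begin{lemma}\label{lem:pairindex}
If $D^2\cJ(\pi)$ is nondegenerate, then $z_\pi$ is an isolated zero of $\cF^E$ of index $\varsigma(-1)^{i(\pi)}$.
\end{lemma}

\begin{proof}
First let $\dot\theta$ be an arbitrary $n\times k$ matrix, and let $\mathcal H$ be the form \eqref{eq:hess} with $\dot Z=0$. Let $X_0\subset X$ consist of the functions of $x$ alone. Let $X_1$ consist of the $\phi\in X$ with $\int\phi\,g\,e^{-w_\pi}=0$ for all bounded $0$-homogeneous $g(x)$. Weighted averaging over the half-spaces $\{(tx,y):t>0,\ y\in\R^l\}$ shows that $X=X_0\oplus X_1$. Both $\dot F$ and $W_\pi:D^2\phi$, for smooth $\phi\in X_0$, are $0$-homogeneous functions of $x$. So $\mathcal H$ is the orthogonal sum of its restrictions to $\{\dot\theta\}\times X_0$ and to $X_1$.

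On functions $w=v_0(x)+c_2|y|^2$, the functional $\cL(\theta,w,0)$ is the pullback of $\cJ$ under a submersion $(\theta,v_0)\mapsto(\operatorname{im}\theta,\,c(\theta)\,v_0\circ\theta^{-1})$. Its fibers have dimension $k^2$. Thus the first restriction has $i(\pi)+k+1$ positive directions and nullity $k^2$. By Lemma~\ref{lem:spectrum}, the second has $l$ positive directions and nullity $kl+l(l+1)/2$. Altogether $\mathcal H$ has $i(\pi)+n+1$ positive directions and nullity
\[
 m_0=k^2+kl+l(l+1)/2.
\]

The functional is invariant under dilations of $\theta$ and under block triangular unimodular changes of $z$. Hence $\ker\mathcal H$ contains the vectors
\[
 \bigl(\theta_\pi(Y_1+cI),\ \langle\nabla w_\pi,Yz\rangle\bigr),\qquad
 Y=\begin{pmatrix}Y_1&0\\Y_2&Y_3\end{pmatrix},
\]
where $\tr Y=0$, $Y_3=Y_3^T$, and $c\in\R$. These depend on $m_0$ parameters. Suppose that such a vector satisfies \eqref{eq:slice} and that its $\dot A_1$ is symmetric and trace-free. The first condition gives $Y+Y^T=0$, so $Y_2=Y_3=0$. The second gives $A_1Y_1+Y_1A_1=0$, so $Y_1=0$, and then $c=0$. The two conditions have codimension $m+k(k-1)/2+1=m_0$. They therefore define a complement of $\ker\mathcal H$. On it, $\mathcal H$ is nondegenerate with $i(\pi)+n+1$ positive directions. Now apply Lemma~\ref{lem:index}.
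\end{proof}

\section{Topology and the degree formula}

For a nonzero subspace $E$, let $\cA_E$ be the convex set of matrices that have, on $E\oplus E^\perp$, the form
\[
 A=\begin{pmatrix}A_1&0\\A_2&B\end{pmatrix},\qquad A_1=A_1^T>0,\quad\tr A_1=1,\quad B=B^T>0.
\]
Each $\cA_E$ is a smooth global section of $GL^+(n)/\R_+SO(n)$. Let $\cF_\tau$ be the map \eqref{eq:F} with parameter $A\in\cA_E$ and
\[
 F_A=f\circ A,\qquad b=\tau\beta,\qquad\beta(A)=\log\det A-n\log|A|.
\]
Fix $\Lambda\ge2$ with $2/\Lambda\le f\le\Lambda/2$. We restrict $w$ to $C_0^{-1}<w<C_0$, where $C_0$ is twice the constant in \eqref{eq:C0}. We restrict $Z$ to a ball on which $|q|\le1/\Lambda$.

For $M\in SL(n)$, the two integrals in \eqref{eq:L} are unchanged when $(A,w,Z)$ is replaced by $(AM,w\circ M,M^TZM)$. Differentiate this at a solution of \eqref{eq:EL} with $\Gamma(w)=\mu I$, and use $\langle\nabla f(z),z\rangle=0$. This gives
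\begin{equation}\label{eq:KW}
 A^TR=-2\mu Z,\qquad R=\int\nabla f(Az)\otimes z\,e^{-w}.
\end{equation}
For $Z=0$ this is the Chou--Wang identity. The lower blocks of $R$ are the matrices $P$ and $N$ of Proposition~\ref{prop:key}.

By \eqref{eq:KW}, the matrix $A^T(R+\tau\nabla\beta)$ is symmetric and trace-free. So $R+\tau\nabla\beta$ is orthogonal to the class $A\,\R_+SO(n)$. Consequently, the zeros of $\cF_\tau$ are the solutions of \eqref{eq:EL} with
\begin{equation}\label{eq:barrier}
 R=-\tau\bigl(A^{-T}-nA/|A|^2\bigr).
\end{equation}
At such a zero,
\begin{equation}\label{eq:blocks}
 |Z|+|P|\le C|\tau|,\qquad NB=-\tau\bigl(I-nB^2/|A|^2\bigr).
\end{equation}
In particular, the zeros of $\cF_0$ correspond bijectively to the solutions of \eqref{eq:u}, through $u=(\det A)^{2/n}w\circ A^{-1}$.

The degree of an isolated compact set of zeros does not depend on $E$. Indeed, the base is contractible, so two sections are joined, up to scalar factors, by a homotopy $A\mapsto AO_t(A)$ with $O_t(A)\in SO(n)$. Along it the zeros move continuously, as $(w\circ O_t,O_t^TZO_t)$. A change of coordinates on the base acts on the variable and on the gradient by maps whose determinants have the same sign.

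Suppose that $A_j$ leaves every compact subset of the base. Along a subsequence, $A_jA_j^T/|A_j|^2$ converges to a singular matrix. Let $E$ be its range. In the section $\cA_E$, the block $A_1$ then has a positive definite limit, while $A_2$ and $B$ tend to zero. We say that $A_j$ \emph{degenerates along} $E$.

\begin{lemma}\label{lem:total}
Let $f$ be positive and smooth. For small $\tau\ne0$, the zero set of $\cF_\tau$ is compact. For small $\tau>0$, its total degree is $\varsigma$.
\end{lemma}

\begin{proof}
Consider the densities $1-t+tf$, $0\le t\le1$. By \eqref{eq:C0} and \eqref{eq:blocks}, the components $w$ and $Z$ of the zeros stay in a compact subset of their domain. If $A_j$ degenerated, then \eqref{eq:crude} would give $N_jB_j\to0$, whereas \eqref{eq:blocks} gives $N_jB_j\to-\tau I$. This proves compactness, uniformly in $t$, and we may take $f=1$.

Then $R=0$, so $Z=0$ and $A$ is scalar. By the J\"orgens--Calabi--Pogorelov theorem, $w=|z|^2/2$. The function $\beta$ has a nondegenerate maximum at the scalar matrix. The form $H_w$ has $n+1$ positive directions. Its kernel consists of the trace-free quadratic forms, on which $d\Gamma^\circ$ is bijective. Lemma~\ref{lem:index} gives the degree $\varsigma$.
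\end{proof}

Now let $\pi=(E,v)$ be a nondegenerate critical pair at infinity, and work in $\cA_E$. Let $\kappa$ be the constant of Proposition~\ref{prop:key} for $(\theta_\pi,w_\pi)$. For small $\tau>0$, define the small number $\eps_\tau$ by
\[
 \kappa\,\eps_\tau\,\omega(\eps_\tau)=\tau.
\]
Let $U$ be a small ball about $z_\pi$ whose closure contains no other zero of $\cF^E$. Let $V$ be a relatively compact open subset of the positive definite cone that contains the zeros of $\Xi$. Put
\[
 \Omega_{\pi,\tau}=\{(A,w,Z):(\theta,w,Z)\in U,\ B/\eps_\tau\in V\}.
\]

\begin{proposition}\label{prop:local}
For small $\tau>0$,
\[
 \deg(\cF_\tau,\Omega_{\pi,\tau})=\varsigma(-1)^{i(\pi)}\nu(\pi).
\]
\end{proposition}

\begin{proof}
Write $\cF_\tau=(-\nabla_B\cL,\mathcal G_{B,\tau})$. The compact part of $\mathcal G_{B,\tau}$ depends continuously on $(B,\tau)$ up to $(0,0)$, where $\mathcal G_{0,0}=\cF^E$. This follows from \eqref{eq:lip} and dominated convergence, since $|\nabla f(Az)||x|$ is bounded. Hence the zeros of $\mathcal G_{B,\tau}$ in $\overline U$ tend to $z_\pi$ as $(B,\tau)\to0$.

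Consider such a zero with $B/\eps_\tau\in\overline V$. We claim that
\begin{equation}\label{eq:Zbound}
 |P|+|Z|\le C(\tau+|B||N|).
\end{equation}
The equation for $A_2$ gives $P=O(\tau)$. The lower blocks of \eqref{eq:KW} give $Z_{21}=O(\tau)$ and $Z_{22}=O(|B||N|)$. Its upper left block gives
\[
 R_{11}=-2\mu A_1^{-1}Z_{11}+O(\tau).
\]
The equation for $A_1$ says that the symmetric part of $R_{11}$ is $aI+O(\tau)$ for some $a\in\R$. Pairing with $A_1$, and using $\tr A_1=1$ and $\tr Z=0$, we obtain $a=2\mu\tr Z_{22}+O(\tau)$. The map $Z_{11}\mapsto A_1^{-1}Z_{11}+Z_{11}A_1^{-1}$ is invertible, so \eqref{eq:Zbound} follows.

Since $\|q\|_{C^1}\le C|Z|$ and $\tau\le C|B|\omega(|B|)$, condition \eqref{eq:hyp} holds along every sequence of such zeros with $\tau\to0$. Proposition~\ref{prop:key} and the homogeneity of $\nabla\Psi$ give
\[
 -\frac{\eps_\tau}\tau\nabla_B\cL=\Xi(B/\eps_\tau)+o(1),
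\]
uniformly on these zeros. Hence a linear homotopy, without zeros on $\partial\Omega_{\pi,\tau}$, replaces the first component by $\Xi(B/\eps_\tau)$. Next, deform $\mathcal G_{B,\tau}$ to $\cF^E$ through $\mathcal G_{tB,t\tau}$. The resulting map is a product. Its degree is given by Lemma~\ref{lem:pairindex} and the definition of $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The finiteness and compactness statements follow from Corollary~\ref{cor:compact}. Fix a relatively compact open subset $V_0$ of the base that contains the $A$-components of all zeros of $\cF_0$. We claim that, for small $\tau>0$, every zero of $\cF_\tau$ lies over $V_0$ or in one of the sets $\Omega_{\pi,\tau}$.

Take $\tau_j\to0$ and zeros with $A_j\notin V_0$. No subsequence can converge to a zero of $\cF_0$, so we may assume that $A_j$ degenerates along some $E$. By \eqref{eq:blocks}, $\tau_j\le C\eps_j|N_j|$, and so \eqref{eq:hyp} holds. Along a subsequence, Proposition~\ref{prop:key} gives a critical pair $\pi$ at infinity with $(\theta_j,w_j,Z_j)\to z_\pi$. With $B=\lim B_j/\eps_j$, it also gives
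\begin{equation}\label{eq:balance}
 \kappa\nabla\Psi(B)B=-\lim_{j\to\infty}\frac{\tau_j}{\eps_j\omega(\eps_j)}\,I.
\end{equation}
The left-hand side is nonzero by Lemma~\ref{lem:weight}. Hence $B$ is invertible and $\eps_j/\eps_{\tau_j}$ has a positive limit. The limit $b$ of $B_j/\eps_{\tau_j}$ satisfies $\nabla\Psi(b)b=-I$, so $b\in V$. This proves the claim.

For small $\tau$ the sets of zeros just described are disjoint, because their limits are distinct. Additivity of the degree, Lemma~\ref{lem:total}, and Proposition~\ref{prop:local} give
\[
 \varsigma=\deg\cF_0+\varsigma\sum_{\pi\text{ at infinity}}(-1)^{i(\pi)}\nu(\pi).
\]
Thus $\deg\cF_0=\varsigma\,d(f)$, and a solution exists if $d(f)\ne0$. If $f$ is nondegenerate, Lemma~\ref{lem:pairindex} with $E=\R^n$ gives \eqref{eq:count}.
\end{proof}

\section{Generic and symmetric data}

We begin with Theorem~\ref{thm:dense}, which is used in the proof of Theorem~\ref{thm:generic}. Let $g$ be the spherical harmonic $\sum z_i^4-\frac3{n+2}$ of degree four, extended to be $0$-homogeneous.

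\begin{lemma}\label{lem:perturb}
Given $\Lambda>2$, there are $c,\delta_0>0$ with the following property. If $0<\delta<\delta_0$, $2/\Lambda\le F\le\Lambda/2$, and $\|F-1-\delta g\|_{L^1}<c\delta$, then $\det D^2u=F$ has an admissible solution.
\end{lemma}

\begin{proof}
Put $G(A)=\int g(Az)e^{-|z|^2/2}$ on $\cA_{\R^n}$. Write $A^{-2}$ as a multiple of $e^Y$, with $Y$ symmetric and trace-free. Then $G$ is a constant multiple of $\int g\,(e^Y[z])^{-n/2}d\sigma$. The harmonic $g$ is orthogonal to polynomials of degree less than four. Hence
\begin{align*}
 G&=c_1\int g\,Y[z]^2d\sigma+O(|Y|^3)\\
 &=c_2\Bigl(\sum_iY_{ii}^2-\frac2{n+2}|Y|^2\Bigr)+O(|Y|^3),
\end{align*}
with $c_1,c_2>0$. So the scalar matrix is a nondegenerate critical point of $G$. Let $V$ be a small ball about it.

For the density $1$, the last two components of $\cF_0$ do not depend on $A$. By Lemma~\ref{lem:index}, they have an isolated zero $(|z|^2/2,0)$ of index $\pm1$. Let $U$ be a small ball about this zero. Now let $F$ be smooth. By \eqref{eq:lip}, the zeros in $\overline U$ of the last two components for the densities $1+t(F-1)$ tend to the center of $U$ as $\delta\to0$, uniformly in $A\in\overline V$ and $t\in[0,1]$. At these zeros $w$ is uniformly Lipschitz. After the substitution $z\mapsto A^{-1}z$, we see that
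\[
 \Bigl|\nabla_A\int\Phi(Az)e^{-w}\Bigr|\le C\|\Phi\|_{L^1}
\]
for $0$-homogeneous $\Phi$. At the zeros with $t=1$ we therefore have $\nabla_A\cL=\delta(\nabla G+O(c)+o(1))$. For small $c$ and $\delta$, the two homotopies in the proof of Proposition~\ref{prop:local} show that $\cF_0$ has degree $\pm1$ on $V\times U$. The solutions so obtained are uniformly bounded from above and below. The case of measurable $F$ follows by approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $f$ be positive and smooth. By connectedness, there is $e\in S^{n-1}$ with $f(e)=f(-e)$. After scaling, this value is $1$. Let $A_\eps$ fix $e$ and multiply $e^\perp$ by $\eps$. Then
\[
 \|f\circ A_\eps-1\|_{L^1}\le C\eps\log(1/\eps),\qquad
 \|g\circ A_\eps^{-1}\|_{C^\alpha}\le C\eps^{-\alpha}.
\]
Put $\delta=\eps^{(1+\alpha)/2}$ and $f_\eps=f+\delta\,g\circ A_\eps^{-1}$. Then $f_\eps\to f$ in $C^\alpha$. For small $\eps$, Lemma~\ref{lem:perturb} applies to $\tilde f\circ A_\eps$ whenever $\tilde f$ is uniformly close to $f_\eps$. Solvability is invariant under linear changes of variables. Hence $f_\eps$ is an interior point of the set of solvable continuous densities.
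\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Openness and local constancy were proved in Corollary~\ref{cor:compact}.

\smallskip\noindent\emph{Density.} For $M\in\mathbb N$, the critical pairs with $|\log v|\le M$ form a compact set, which depends upper semicontinuously on $f$. So the set of $f$ for which all these pairs are nondegenerate is open. By Baire's theorem it suffices to show that it is dense.

In H\"older spaces, \eqref{eq:pair} is a smooth Fredholm system of index zero. Its linearization is invertible exactly when $D^2\cJ$ is nondegenerate. A variation of $f$ can have arbitrary values and normal derivatives on $E\cap S^{n-1}$. By compactness, finitely many variations make the linearization onto at all the pairs in question. By Sard's theorem, a small perturbation of $f$ then makes $D^2\cJ$ nondegenerate at every critical pair with $|\log v|\le M$. These pairs are finite in number. Under further small perturbations, only their continuations can satisfy the same bound.

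We now arrange \eqref{eq:nd} for one pair at a time. Adding $t\dist(z,E)^2$ to $f$ on the sphere keeps $(E,v)$ critical. It replaces $\Psi$ by $\Psi+t\Psi_1$, where $\Psi_1$ has the same homogeneity and is positive for $B\ne0$. Suppose that $\nabla(\Psi+t\Psi_1)(B)=0$ with $B\ne0$. By Euler's identity, $-t$ is a critical value of $\Psi/\Psi_1$ on the manifold of matrices having the rank of $B$. This function is smooth on each such manifold. By Sard's theorem, \eqref{eq:nd} holds for almost every $t$.

\smallskip\noindent\emph{Nonvanishing of $d$.} For $n=2$ and $f=2+\cos4\vartheta$, two lines are maxima, of weight $1$, and two are minima, of weight $0$. Thus $d=-1$ near $f$.

Let $n\ge3$ and $E_0=e_n^\perp$. By Theorem~\ref{thm:dense} and the density just proved, there is a nonconstant nondegenerate $f_0$ on $E_0$ that has a solution $v_0$. We choose $f$ with the expansion
\[
 f=f_0(x)+z_nf_1(x)+\tfrac12z_n^2f_2(x)+O(z_n^3),\qquad x\in E_0.
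\]
The critical pairs of $f$ contained in $E_0$ are those of the finitely many critical pairs $(E,v)$ of $f_0$ that satisfy
\[
 \int_{E\cap S^{n-1}}f_1\,x\,v^{-k/2}=0.
\]
This linear condition on $f_1$ for $(E_0,v_0)$ implies none of the others. Indeed, an implication would make one vector measure a linear image of the other. That forces $E=E_0$ and $v/v_0$ constant, so $v=v_0$. Hence we can choose $f_1$ so that $\pi_0=(E_0,v_0)$ is the only critical pair of $f$ in $E_0$.

With $k=n-1$, the function $f_2$ enters $\psi(e_n)$ through $\int f_2\,v_0^{1-k/2}$. It enters $D^2\cJ(\pi_0)$ only in the block of variations of $E_0$, through $\int f_2\,x\otimes x\,v_0^{-k/2}$. Both integrals are over the unit sphere of $E_0$. These functionals of $f_2$ are linearly independent, because $v_0$ is not quadratic. Choose $f_2$ so that $\psi(e_n)=0$ and the second integral is a large multiple of the identity. Since $H_{v_0}$ is nondegenerate, so is $D^2\cJ(\pi_0)$.

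Repeat the density argument for the pairs with $E\not\subset E_0$, using only perturbations divisible by $z_n^4$. For a given $M$ these pairs still form a compact set, since $\pi_0$ is isolated. The perturbations still fill the finite-dimensional cokernels, since $E\setminus E_0$ is dense in $E$. We may therefore assume that every critical pair other than $\pi_0$ is nondegenerate.

Put $f_t=f+tz_n^2$ on the sphere. By the proof of Theorem~\ref{thm:blowup}, pairs of dimension at most $n-1$ can blow up only at pairs of dimension at most $n-2$ that violate \eqref{eq:nd}. There are none. So for small $t$ the pairs of $f_t$ at infinity are the continuations of those of $f$. For small $t\ne0$ they are all nondegenerate. Only the weight of $\pi_0$ depends on $t$: it is $1$ for $t<0$ and $0$ for $t>0$. Hence $|d(f_t)-d(f_{-t})|=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyclic}]
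The only proper nonzero invariant subspaces are the axis and the equatorial plane. For a critical pair on the plane, $\Psi(I)$ is a positive multiple of $\bar f''(\pi/2)$. For one on the axis, substitute $x=\cot\vartheta$ in \eqref{eq:psi} and integrate by parts. This shows that $\Psi(I)$ is a positive multiple of $\int_0^\pi\bar f'\cot\vartheta\,d\vartheta$. Let $\tau_j\to0$ have the common sign of these two numbers.

On $\cA_{\R^3}$, the map $\cF_\tau$ preserves the triples that are invariant under the rotation. So do the homotopies in Lemmas~\ref{lem:index} and~\ref{lem:total}. The restricted map thus has degree $\pm1$ for either sign of $\tau$, and $\cF_{\tau_j}$ has an invariant zero. Its matrix $A_j$ is scalar on the axis and on the plane.

Suppose that $A_j$ degenerates along one of these subspaces. Then \eqref{eq:balance} holds with $B$ a positive multiple of $I$; its derivation did not use nondegeneracy. Taking the trace shows that $\Psi(I)$ is zero or has the sign of $-\tau_j$, a contradiction. Hence a subsequence of the zeros converges to a zero of $\cF_0$.
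\end{proof}

\medskip
\noindent\emph{An open set of counterexamples.}
The Chou--Wang obstruction rules out a solution when $\langle\nabla f(z),Yz\rangle$ is nonnegative and not identically zero for some matrix $Y$. The last proposition shows that Theorem~\ref{thm:dense} fails in $C^3$, and that this obstruction is not the only one.

\begin{proposition}
Let $f=M[z]/|z|^2$, where $M$ is positive definite with distinct eigenvalues. Then \eqref{eq:h} has no solution for any smooth $\tilde f$ sufficiently close to $f$ in $C^3$. Some of these $\tilde f$ are not subject to the Chou--Wang obstruction.
\end{proposition}

\begin{proof}
On the sphere, $\langle\nabla f,Mz\rangle=2(|Mz|^2-M[z]^2)$, which is positive except at eigenvectors of $M$. A critical pair satisfies $\int_E\nabla f\otimes x\,e^{-v}=0$. So $E$ must be an eigenline, and in particular there is no solution for $f$. For the eigenline with eigenvalue $\lambda$, let $M'=M-\lambda I$ on $E^\perp$. Then $\psi(\eta)=cM'[\eta]/|\eta|$ with $c>0$, and
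\[
 \langle\nabla\psi(\eta),M'\eta\rangle\ge c|M'\eta|^2/|\eta|>0\qquad(\eta\ne0).
\]
Thus $\nabla\Psi(B):M'B>0$ for $B\ne0$, and \eqref{eq:nd} holds. By Theorem~\ref{thm:blowup}, solutions for a sequence $\tilde f_j\to f$ would be bounded from above and below. A subsequence would converge to a solution for $f$, which is impossible.

The function $f$ has $2n$ nondegenerate critical points on the sphere. Choose $\tilde f$ so that any $n$ of the corresponding critical points are linearly independent. If $\langle\nabla\tilde f,Yz\rangle\ge0$, this function has a minimum at each of them. By nondegeneracy, each of them is then an eigenvector of $Y$. Hence $Y$ is scalar, and $\langle\nabla\tilde f,Yz\rangle$ vanishes identically.
\end{proof}

\medskip
\noindent\textbf{Declaration of AI use.} This paper was written by an AI system.

\end{document}
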